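\documentclass[leqno,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}

\newcommand{\ZF}{\ensuremath{\mathsf{ZF}}}
\newcommand{\ZFC}{\ensuremath{\mathsf{ZFC}}}
\newcommand{\ZFA}{\ensuremath{\mathsf{ZFA}}}
\newcommand{\AC}{\ensuremath{\mathsf{AC}}}
\newcommand{\KM}{\ensuremath{\mathsf{KM}}}
\newcommand{\MC}{\ensuremath{\mathsf{MC}}}
\newcommand{\LW}{\ensuremath{\mathsf{LW}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\st}{\;|\;}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

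\title{The Krein--Milman theorem implies the axiom of choice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Krein--Milman theorem says that a nonempty compact convex subset of a Hausdorff locally convex space has an extreme point. Bell and Fremlin showed in 1972 that this theorem and the Boolean prime ideal theorem together imply the axiom of choice. We prove that over \ZF\ the Krein--Milman theorem implies the axiom of choice by itself. To each linearly ordered set we attach a convex set whose extreme points code its well-orderings, and we show without choice that this convex set is compact. In the compactness proof only the ordinal-algebraic coordinates matter, and a linear order makes those ordinal definable, by an observation of Fuchs, Gitman and Hamkins. We also determine the exact strength of the theorem in set theory with atoms. There it holds if and only if every compact convex set is well-orderable, and if and only if every set that cannot be well-ordered includes an uncountable union of countably many finite sets. It lies strictly between the axiom of multiple choice and the well-orderability of all linearly ordered sets.
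\end{abstract}

\section{Introduction}

The Krein--Milman theorem~\cite{KreinMilman}, in the basic form that we denote by \KM, says that every nonempty compact convex subset of a Hausdorff locally convex real vector space has an extreme point. The usual proof goes through Zorn's lemma, and the question of how much choice is really needed dates from the early 1970s. Bell and Fremlin~\cite{BellFremlin} proved that \KM\ and the Boolean prime ideal theorem together imply the axiom of choice \AC. They construct a dual unit ball whose extreme points code choice functions, and they need the prime ideal theorem in order to know that this ball is compact. In the other direction, Pincus~\cite{Pincus} showed that \KM\ can hold while \AC\ fails, provided that atoms are allowed. Whether \KM, which is form 65 of~\cite{HowardRubin}, implies \AC\ in \ZF\ has to our knowledge remained open. The difficulty is that compact sets become scarce in the absence of choice, so that there may be very little to which \KM\ can be applied.

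It turns out that there is always enough. We settle the question for \ZF, and we find a combinatorial equivalent of \KM\ in \ZFA, set theory with a set of atoms. Let us call a set \emph{Russell-free} if the union of every $\omega$-sequence of its finite subsets is countable.

\begin{thm}\
\begin{enumerate}
 \item Over \ZF, the Krein--Milman theorem is equivalent to the axiom of choice. Indeed, to each linearly ordered set $X$ one can attach a nonempty convex subset $K(X)$ of a power of $\R$ which is compact, provably in \ZF, and which has an extreme point exactly when $X$ can be well-ordered.
 \item Over \ZFA, the Krein--Milman theorem is equivalent to the well-orderability of all Russell-free sets, and also to the well-orderability of all compact convex sets. In particular, \AC\ is equivalent over \ZFA\ to the conjunction of \KM\ with choice for countable families of finite sets.
\end{enumerate}
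\end{thm}

The first statement is proved in section~\ref{sec:classic} (theorems~\ref{thm:extreme}, \ref{thm:linear} and~\ref{thm:main}) and the second in section~\ref{sec:atoms} (theorem~\ref{thm:atoms} and corollary~\ref{cor:atoms}). The set $K(X)$ is obtained by iterating the Bell--Fremlin ball transfinitely, along the tree of all attempts to well-order $X$, and the main task is to prove it compact.

For this we use a notion and an observation from the study of Ehrenfeucht's lemma by Fuchs, Gitman and Hamkins~\cite[section~4]{FGH}. Following Hamkins and Leahy~\cite{HamkinsLeahy}, they consider the \emph{ordinal-algebraic} sets, the members of finite ordinal-definable sets. They show that Ehrenfeucht's argument, which needs the canonical well-ordering of the ordinal-definable sets, extends to the ordinal-algebraic sets precisely when the two classes agree, and they observe that a definable linear order makes them agree. We shall see that compactness behaves in the same way. To find a cluster point of a filter on $K(X)$, it is enough to deal with the coordinates that are ordinal algebraic over that filter, and a linear order on $X$ brings all of these under the canonical well-ordering. The closest earlier compactness result is due to Morillon~\cite{Morillon}, who proved in \ZF\ that the unit ball of $\ell^2(I)$ is weakly compact for linearly orderable $I$, and who showed that choice for countable families of finite sets gives the compactness of closed, $\ell^1$-bounded subsets of $[0,1]^I$ for arbitrary $I$.

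Finally, in section~\ref{sec:MC} we locate \KM\ among the classical principles that are equivalent to \AC\ in \ZF\ but not in \ZFA. It follows from the axiom of multiple choice, it implies that linearly ordered sets are well-orderable, and neither implication reverses (theorem~\ref{thm:strict}). The model for the first of these separations exploits algebraic elements that fail to be definable.

\section{The classic Krein--Milman theorem}
\label{sec:classic}

We work in \ZFA\ unless stated otherwise, so that everything applies to \ZF\ as well. A space is \emph{compact} if each open cover has a finite subcover. Equivalently, and without any use of choice, each filter on it has a cluster point; filters are always proper. By a \emph{compact convex set} we mean a compact convex subset of a Hausdorff locally convex real vector space.

Let us first describe the convex sets that we shall use. Given a set $X$, let $T$ be the collection of injective functions from ordinals into $X$. This is a set by Hartogs' theorem, and it is a tree under inclusion. We call its members \emph{nodes}, the \emph{level} of a node is its domain, and an \emph{antichain} is a set of pairwise incomparable nodes. The maximal chains of $T$ correspond to the well-orderings of $X$, since a maximal chain consists of the initial segments of a bijection from an ordinal onto $X$.

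\begin{defn}
For any set $X$, let
\[ K(X)=\Bigl\{x\in\R^T \Bigm| \sum_{t\in S}|x(t)|\le 1\text{ for every finite antichain }S\subseteq T\Bigr\}, \]
with the topology inherited from the product space $\R^T$.
\end{defn}

Thus $K(X)$ is a closed convex subset of $[-1,1]^T$ containing $0$. For finite $X$ it is a Hanner polytope, built from intervals by alternating $\ell^1$-sums and $\ell^\infty$-sums.

\begin{thm}\label{thm:extreme}
The extreme points of $K(X)$ are the functions that take values $\pm1$ on some maximal chain of $T$ and vanish elsewhere. So $K(X)$ has an extreme point if and only if $X$ can be well-ordered.
\end{thm}

\begin{proof}
Let $x$ be an extreme point. We claim that its support $\{t\st x(t)\neq0\}$ is a chain. If not, take two incomparable nodes in the support, let $r$ be their longest common initial segment, and let $r_0\neq r_1$ be the one-point extensions of $r$ that lie below them. For $i=0,1$, put
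\[ C_i=\{t\in T\st r_i\subseteq t\}\qquad\text{and}\qquad m_i=\sup\Bigl\{\sum_{t\in S}|x(t)|\Bigm| S\subseteq C_i\text{ is a finite antichain}\Bigr\}. \]
Then $0<m_i\le1$. Let $\delta=\min(m_0,m_1)$, and define $x^+$ and $x^-$ by
\[ x^\pm(t)=\begin{cases}(1\pm\delta/m_0)\,x(t)&\text{if }t\in C_0,\\ (1\mp\delta/m_1)\,x(t)&\text{if }t\in C_1,\\ x(t)&\text{otherwise.}\end{cases} \]
All the multipliers here are nonnegative. To see that $x^\pm\in K(X)$, consider a finite antichain $S$. If $S$ misses $C_0\cup C_1$, then $x^\pm$ agrees with $x$ on $S$. Otherwise $S$ contains no initial segment of $r$, and so each node of $S'=S\setminus(C_0\cup C_1)$ is incomparable with each node of $C_0\cup C_1$. The union of $S'$ with an antichain in $C_0$ and an antichain in $C_1$ is therefore again an antichain. It follows that
\[ \sum_{t\in S}|x^\pm(t)|\ \le\ \sum_{t\in S'}|x(t)|+(m_0\pm\delta)+(m_1\mp\delta)\ =\ \sum_{t\in S'}|x(t)|+m_0+m_1\ \le\ 1. \]
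So $x$ is the midpoint of the two distinct points $x^\pm$ of $K(X)$, which is impossible. This proves the claim.

Now, every function $T\to[-1,1]$ whose support is a chain belongs to $K(X)$. Hence if $t$ is comparable with all nodes in the support of $x$, then $|x(t)|=1$, for otherwise we could move the value at $t$ slightly in both directions. Thus the support is a maximal chain, and $|x|=1$ on it.

Conversely, suppose that $x$ has the stated form and is the midpoint of $y,z\in K(X)$. Then $y$ and $z$ agree with $x$ on the chain. Any other node $t$ is incomparable with some node $s$ of the chain, so $|y(t)|\le1-|y(s)|=0$, and similarly for $z$. Hence $y=z=x$.
\end{proof}

We turn to compactness. A well-ordered family of coordinates presents no difficulty, by the following standard argument (compare~\cite{Loeb}).

\begin{lem}\label{lem:refine}
Let $\cF$ be a filter on a set $Z$, and let $\langle f_\xi\st\xi<\lambda\rangle$ be a sequence of functions $Z\to[-1,1]$. Then there is a filter $\cF'\supseteq\cF$, definable from these data, along which every $f_\xi$ converges, and which is generated by $\cF$ together with some sets of the form $f_\xi^{-1}[I]$, where $I$ is an open interval with rational endpoints.
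\end{lem}

\begin{proof}
Proceed by recursion on $\xi$, taking unions at limit stages. At stage $\xi$, the cluster values of $f_\xi$ along the current filter form a nonempty closed subset of $[-1,1]$. Take the least one, and adjoin $f_\xi^{-1}[I]$ for all the rational open intervals $I$ containing it.
\end{proof}

In particular, $[0,1]^J$ is compact whenever $J$ is well-orderable. The tree $T$ need not be well-orderable, of course, and this is where algebraicity comes in.

Fix a parameter $p$ from which $X$ can be defined. From now on, \emph{definable} will mean definable from $p$ and ordinals. By the reflection theorem, which holds in \ZFA\ just as in \ZF, the definable sets form a class that has a well-ordering defined from $p$; see~\cite{MyhillScott}. A node is \emph{algebraic} if it belongs to a finite definable set. This is the internal notion of ordinal algebraicity from~\cite{FGH}, relativized to $p$, and the set of algebraic nodes is itself definable. We need two simple facts, of which the second is the observation from~\cite[section~4]{FGH} mentioned in the introduction.

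\begin{obs}\label{obs:alg}\
\begin{enumerate}
 \item If a finite set $W$ of nodes is definable from finitely many algebraic nodes, then every member of $W$ is algebraic.
 \item If $X$ has a definable linear order, then every algebraic node is definable, and so the set of algebraic nodes is well-orderable.
\end{enumerate}
\end{obs}

\begin{proof}
For the first statement, let $W$ be defined from $s_1,\dots,s_m$, where $s_i$ lies in the finite definable set $O_i$. Apply the same definition to all tuples in $O_1\times\dots\times O_m$, and take the union of those outcomes that are finite sets. This is a finite definable set including $W$.

For the second, order $T$ first by level and then lexicographically. An algebraic node is then the $n$th member of a finite definable set, for some $n$.
\end{proof}

The next lemma is the heart of the matter. It says that the coordinates which are not algebraic take care of themselves.

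\begin{lem}\label{lem:key}
Let $\cF$ be a definable filter on $K(X)$. Suppose that $J$ is a well-orderable set of algebraic nodes, and that $x(t)$ converges to $0$ along $\cF$ for every algebraic node $t\notin J$. Then $\cF$ has a cluster point in $K(X)$.
\end{lem}

\begin{proof}
Apply lemma~\ref{lem:refine} to the coordinate functions $x\mapsto x(t)$ for $t\in J$, obtaining $\cF'\supseteq\cF$. Every algebraic coordinate converges along $\cF'$. Define $v\in\R^T$ by letting $v(t)$ be this limit when $t$ is algebraic, and $v(t)=0$ when it is not. We claim that every neighborhood of $v$ meets every member of $\cF$. This will suffice, because $K(X)$ is closed in $\R^T$.

If the claim fails, there are an integer $k\ge1$ and a finite set $E$ of nodes such that
\[ \{x\in K(X)\st |x(t)-v(t)|\ge1/k\text{ for some }t\in E\}\in\cF. \]
For a finite set $F$ of nodes, write
\[ Z(F)=\{x\in K(X)\st |x(t)|\ge 1/k\text{ for some }t\in F\}. \]
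Let $F_0$ be the set of non-algebraic nodes in $E$. Since the algebraic coordinates converge to those of $v$ along $\cF'$, we have $Z(F_0)\in\cF'$. Only finitely many of the added generators of $\cF'$ are needed to witness this. So there are nodes $s_1,\dots,s_m\in J$ and rational intervals $I_1,\dots,I_m$ such that the set
\[ U=\{x\in K(X)\st x(s_i)\in I_i\text{ for }i=1,\dots,m\} \]
belongs to $\cF'$, and $Z(F_0)$ belongs to the filter $\cF_U\subseteq\cF'$ generated by $\cF$ and $U$. Although $\cF'$ need not be definable, $\cF_U$ is definable from $s_1,\dots,s_m$.

Let $\Lambda$ be the finite set of levels of the nodes in $F_0$. Call a finite set $F$ \emph{blocking} if it consists of non-algebraic nodes with levels in $\Lambda$ and $Z(F)\in\cF_U$. Thus $F_0$ is blocking, while the empty set is not, since $Z(\emptyset)=\emptyset$. Let $\cA$ be the family of blocking sets of the least possible size $n\geq1$.

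We show that $\cA$ is finite. The sunflower lemma of Erd\H{o}s and Rado~\cite{ErdosRado} states that for any $n$ and $N$, every sufficiently large finite family of $n$-element sets has $N$ distinct members whose pairwise intersections all coincide. So if $\cA$ were infinite, then for $N=k|\Lambda|+1$ we could find distinct $F_1,\dots,F_N\in\cA$ and a set $R$, necessarily of size less than $n$, with $F_i\cap F_j=R$ whenever $i\neq j$. Each level of $T$ is an antichain, so a point $x\in K(X)$ satisfies $|x(t)|\ge1/k$ for at most $k|\Lambda|$ nodes $t$ with levels in $\Lambda$. It cannot therefore do so somewhere in each of the $N$ disjoint sets $F_i\setminus R$. In other words,
\[ Z(F_1)\cap\dots\cap Z(F_N)\subseteq Z(R). \]
But then $R$ is blocking, contrary to the minimality of $n$.

Hence $\bigcup\cA$ is a nonempty finite set of nodes, and it is definable from the algebraic nodes $s_1,\dots,s_m$. By observation~\ref{obs:alg}, its members are algebraic. This is a contradiction, since blocking sets contain no algebraic nodes.
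\end{proof}

\begin{thm}\label{thm:linear}
If $X$ can be linearly ordered, then $K(X)$ is compact.
\end{thm}

\begin{proof}
Let $<$ be a linear order on $X$ and let $\cF$ be any filter on $K(X)$. Take the parameter $p$ to be $\langle X,<,\cF\rangle$. By observation~\ref{obs:alg}, the set $J$ of all algebraic nodes is well-orderable, and so $\cF$ has a cluster point by lemma~\ref{lem:key}.
\end{proof}

Let \LW\ be the statement that every linearly ordered set can be well-ordered. By a theorem of H.~Rubin, \ZF\ proves that \AC\ holds as soon as the power set of every ordinal can be well-ordered; in particular, \LW\ implies \AC\ in \ZF\ (see~\cite[theorem~9.1]{Jech}). This is the one place in our argument where atoms must be excluded.

\begin{thm}\label{thm:main}
In \ZFA, the Krein--Milman theorem implies \LW. In \ZF, it is equivalent to the axiom of choice.
\end{thm}

\begin{proof}
Assume \KM, and let $X$ be linearly ordered. The nonempty convex set $K(X)$ is compact by theorem~\ref{thm:linear}, so it has an extreme point, and $X$ can be well-ordered by theorem~\ref{thm:extreme}. Thus \LW\ holds, and in \ZF\ we obtain \AC\ from Rubin's theorem. That \AC\ implies \KM\ is classical (and is also contained in lemma~\ref{lem:exists} below).
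\end{proof}

It follows that the familiar stronger forms of the theorem, such as the statement that a compact convex set is the closed convex hull of its extreme points, are equivalent to \AC\ as well. The proof also gives specific counterexamples: in any model of \ZF\ where the reals cannot be well-ordered, such as Solovay's model, $K(\R)$ is a compact convex set without extreme points. Moreover, only a special case of \KM\ was used.

\begin{cor}
Over \ZF, the axiom of choice is equivalent to the following statement: whenever the dual unit ball of a normed space is weak$^*$ compact, it has an extreme point.
\end{cor}

\begin{proof}
Consider the finitely supported real functions on $T$. Take the convex hull of the functions that have values $\pm1$ on a finite antichain and vanish elsewhere. Its Minkowski functional dominates the supremum norm, and so it is a norm. The dual unit ball, with the weak$^*$ topology, is exactly $K(X)$.
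\end{proof}

\begin{question}
Over \ZF, how strong is the Krein--Milman theorem for weakly compact convex subsets of Banach spaces?
\end{question}

\section{A combinatorial form of the Krein--Milman theorem}
\label{sec:atoms}

A linear order on $X$ is more than the compactness proof requires. We now determine exactly when $K(X)$ is compact, and this will yield a form of \KM\ that mentions neither topology nor convexity. Recall that $X$ is Russell-free if the union of every $\omega$-sequence of finite subsets of $X$ is countable, where finite sets count as countable. Linearly ordered sets are Russell-free, while the set of Russell's socks is not.

\begin{lem}\label{lem:russell}
Every compact convex set is Russell-free.
\end{lem}

\begin{proof}
Let $K$ be a compact convex set, and let $\langle F_n\st n<\omega\rangle$ be a sequence of finite subsets of $K$, which we may take to be nonempty. For distinct $a,b\in K$ there is a continuous seminorm that does not vanish at $a-b$, and it is bounded on $K$. So the sets $(1-\varepsilon)a+\varepsilon K$ and $(1-\varepsilon)b+\varepsilon K$ are disjoint for all sufficiently small $\varepsilon>0$. Let $\varepsilon_n$ be the largest number of the form $1/j$, with $j\ge2$ an integer, for which the maps
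\[ \varphi_{n,a}(x)=(1-\varepsilon_n)a+\varepsilon_nx\qquad(a\in F_n) \]
have pairwise disjoint ranges on $K$. These are continuous injections of $K$ into itself. For each enumeration $e=\langle a_1,\dots,a_r\rangle$ of $F_n$ without repetitions, put $\psi_{n,e}=\varphi_{n,a_1}\circ\dots\circ\varphi_{n,a_r}$. For fixed $n$, these maps again have pairwise disjoint ranges. Now let
\[ C_n=\bigcup_{e_0,\dots,e_n}(\psi_{0,e_0}\circ\dots\circ\psi_{n,e_n})[K], \]
where $e_i$ ranges over the enumerations of $F_i$. This is a finite union of pairwise disjoint nonempty compact sets, and $C_{n+1}\subseteq C_n$. By compactness there is a point $z$ in all the $C_n$. For each $n$, the point $z$ lies in exactly one of the pieces of $C_n$, and so it singles out an enumeration $e_n$ of $F_n$. Hence $\bigcup_nF_n$ is countable.
\end{proof}

For the converse we can no longer make all the algebraic nodes definable. The shape of the tree, however, allows us to order all the ones that matter by means of countably many finite choices.

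\begin{thm}\label{thm:compact}
The set $K(X)$ is compact if and only if $X$ is Russell-free.
\end{thm}

\begin{proof}
The set $X$ injects into $K(X)$, by sending $a$ to the characteristic function of the single node $\langle a\rangle$. So the forward implication follows from lemma~\ref{lem:russell}.

Suppose that $X$ is Russell-free, let $\cF_0$ be a filter on $K(X)$, and take the parameter $p$ to be $\langle X,\cF_0\rangle$. An \emph{orbit} is a nonempty finite definable set of nodes with no nonempty proper definable subset. The orbits partition the algebraic nodes, each orbit lies within one level, and the set of orbits has a definable well-ordering.

If $O$ is an orbit on level $\alpha$ and $\beta\le\alpha$, then $O\rest\beta=\{t\rest\beta\st t\in O\}$ is also an orbit, since a nonempty proper definable subset of it would pull back to one of $O$. We say that $O\rest\beta$ lies \emph{below} $O$. This partially orders the orbits, and the orbits below a given one form a chain. If a node of one orbit is an initial segment of a node of another, then the first orbit lies below the second.

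Apply lemma~\ref{lem:refine} to the functions $f_O(x)=\max_{t\in O}|x(t)|$, listed according to the definable well-ordering of the orbits. We obtain a definable filter $\cF\supseteq\cF_0$ along which each $f_O$ converges to some $c_O\ge0$. Let $J$ be the union of the orbits $O$ with $c_O>0$. All other algebraic coordinates converge to $0$ along $\cF$. By lemma~\ref{lem:key}, it remains only to well-order $J$, for a cluster point of $\cF$ is also a cluster point of $\cF_0$.

For $k\ge1$, let $\cO_k$ be the set of orbits with $c_O>1/k$. It has no $k$ pairwise incomparable members. Indeed, given such $O_1,\dots,O_k$, some $x\in K(X)$ would satisfy $f_{O_i}(x)>1/k$ for all $i$, and the witnessing nodes would form an antichain on which $|x|$ sums to more than $1$. So we may take a set $\{O_1,\dots,O_l\}$ of pairwise incomparable members of $\cO_k$ of the largest possible size, using the well-ordering of the orbits to select and enumerate it. Every member of $\cO_k$ is comparable with some $O_i$. The members comparable with a fixed $O_i$ form a chain, because two incomparable ones would both lie above $O_i$ and could replace it, giving a larger set. Thus $\cO_k$ is covered by finitely many chains, uniformly in $k$. Altogether we have a sequence $\langle\cC_n\st n<\omega\rangle$ of chains whose union is the set of orbits with $c_O>0$.

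For each $n$ and each number $r$ that occurs as the size of an orbit in $\cC_n$, let $O_{n,r}$ be the lowest orbit of size $r$ in $\cC_n$. Restriction maps every orbit of size $r$ in $\cC_n$ onto $O_{n,r}$, and therefore does so bijectively. Let $B_{n,r}$ be the finite set of ordinals at which some two members of $O_{n,r}$ first differ, and let
\[ D_{n,r}=\{t(\beta)\st t\in O_{n,r},\ \beta\in B_{n,r}\}. \]
These are finite subsets of $X$, and so their union is countable. Fix a linear order on this union. The members of $O_{n,r}$ have distinct restrictions to $B_{n,r}$, and comparing these restrictions lexicographically gives a linear order on $O_{n,r}$. We transfer it to each orbit of size $r$ in $\cC_n$ by the restriction bijection, using the least $n$ when an orbit belongs to several chains. Now $J$ is the union of a well-ordered family of disjoint finite sets, each equipped with a linear order, and so $J$ can be well-ordered.
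\end{proof}

We shall also need a version of the usual existence proof for extreme points. It uses convex functions in place of linear functionals, so as to avoid the Hahn--Banach theorem.

\begin{lem}\label{lem:exists}
Let $K$ be a nonempty compact convex set, and let $\Phi$ be the set of continuous convex functions $K\to[0,1]$. If there is a function selecting a nonempty finite subset from each nonempty subset of $\Phi$, then $K$ has an extreme point.
\end{lem}

\begin{proof}
By a segment we mean a closed line segment in $K$ with distinct endpoints. Call a nonempty closed set $S\subseteq K$ \emph{extremal} if it includes every segment that has an interior point in $S$. For instance, $K$ is extremal.

Suppose that an extremal set $S$ includes a segment, with midpoint $a$ and an endpoint $b$. If $q$ is a continuous seminorm with $q(b-a)>0$, then a suitable multiple of $x\mapsto q(x-a)$ belongs to $\Phi$ and is not affine on this segment. So the set of members of $\Phi$ that fail to be affine on some segment in $S$ is nonempty. Let $g$ be the sum of its selected finite subset. Since all the summands are convex, $g$ also fails to be affine on some segment in $S$, and in particular it is not constant on $S$. Let $S'$ be the set of points where $g$ attains its maximum over $S$. This is a proper subset of $S$, and it is extremal, because a convex function on a segment that is maximal at an interior point is constant.

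Iterate $S\mapsto S'$, starting from $K$ and taking intersections at limit stages; these are extremal by compactness. By Hartogs' theorem the process must stop, and it stops at an extremal set that includes no segment. Any point of that set is an extreme point of $K$.
\end{proof}

\begin{thm}\label{thm:atoms}
Over \ZFA, the following are equivalent:
\begin{enumerate}
 \item\label{item:KM} The Krein--Milman theorem.
 \item\label{item:RF} Every Russell-free set can be well-ordered.
 \item\label{item:WO} Every compact convex set can be well-ordered.
\end{enumerate}
\end{thm}

\begin{proof}
\ref{item:KM}$\implies$\ref{item:RF}. If $X$ is Russell-free, then $K(X)$ is compact by theorem~\ref{thm:compact}. So it has an extreme point, and $X$ can be well-ordered by theorem~\ref{thm:extreme}.

\ref{item:RF}$\implies$\ref{item:WO}. This is immediate from lemma~\ref{lem:russell}.

\ref{item:WO}$\implies$\ref{item:KM}. Let $K$ be a nonempty compact convex set. It is well-orderable, and so $[0,1]^K$ is a compact convex set by lemma~\ref{lem:refine}. Hence $[0,1]^K$ is well-orderable too, and so is its subset $\Phi$. Now apply lemma~\ref{lem:exists}.
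\end{proof}

Thus, even in the presence of atoms, the prime ideal theorem can be replaced in the result of Bell and Fremlin by a very weak fragment of choice.

\begin{cor}\label{cor:atoms}
Over \ZFA, the axiom of choice is equivalent to the conjunction of \KM\ with the statement that every countable family of nonempty finite sets has a choice function.
\end{cor}

\begin{proof}
The latter statement lets us choose enumerations of countably many finite sets at once, and so it implies that every set is Russell-free.
\end{proof}

\section{Krein--Milman versus multiple choice}
\label{sec:MC}

The axiom of multiple choice \MC\ states that for each family of nonempty sets, some function selects a nonempty finite subset of every member. It is to \AC\ as algebraicity is to definability. Over \ZFA\ it implies \LW, and it is strictly weaker than \AC\ (see~\cite[chapter~9]{Jech}).

Several theorems have been shown to imply \AC\ in \ZF\ by deriving \MC\ from them, as in Blass's proof~\cite{Blass} for the existence of bases of vector spaces. For bases, the appeal to the axiom of foundation has recently been removed~\cite{FMR}. Nothing of the kind is possible for \KM, which follows from \MC\ by lemma~\ref{lem:exists}; this recovers Pincus's consistency result mentioned in the introduction. We shall now see that the route through \MC\ is not available either.

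\begin{thm}\label{thm:strict}
The implications $\MC\implies\KM\implies\LW$ hold in \ZFA. If \ZFA\ is consistent, then neither can be reversed in \ZFA.
\end{thm}

\begin{proof}
The implications are given by lemma~\ref{lem:exists} and theorem~\ref{thm:main}. For the separations we use permutation models with finite supports, as in~\cite[chapter~4]{Jech}. Recall that a set in such a model is well-orderable there just in case a single finite set of atoms supports all of its members.

In the basic Fraenkel model, \LW\ holds \cite[chapter~9]{Jech}. The set of atoms is not well-orderable there, but it is Russell-free, since all terms of a sequence of finite sets of atoms are included in any support of the sequence. So \KM\ fails by theorem~\ref{thm:atoms}.

For the other separation, start with a model of $\ZFA+\AC$ whose set $A$ of atoms is countably infinite. Let $k$ be an algebraic closure of the two-element field, and make $A$ into a vector space over $k$ with basis $e_0,e_1,\dots$. Let $\mathcal N$ be the permutation model determined by the group of all \emph{semilinear} bijections of $A$, with finite supports.

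For a subspace $L$, let $\Fix(L)$ be the group of linear automorphisms of $A$ that fix $L$ pointwise. For $d\ge1$, let $L_d$ be the span of $e_0,\dots,e_{d-1}$, and put $H_d=\Fix(L_d)$. For $n\ge1$, let $k_n$ be the subfield of $k$ with $2^{n!}$ elements, and let $\Gamma_n=\mathrm{Gal}(k/k_n)$ act on $A$ coordinatewise. The groups $\Gamma_n$ decrease, have finite index in $\Gamma_1$, and normalize every $H_d$. The pointwise stabilizer of the finite set $k_ne_0+\dots+k_ne_{d-1}$ is $H_d\Gamma_n$, and every finite set of atoms is included in one of this form. So a set has finite support exactly when it is fixed by some $H_d$ and some $\Gamma_n$.

The axiom \MC\ fails in $\mathcal N$. A multiple choice function for the nonempty subsets of $A$ would be fixed by some $H_d$, and so it would select a nonempty finite $H_d$-invariant subset of $A\setminus L_d$. But $H_d$ acts transitively on this infinite set.

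To prove \KM\ in $\mathcal N$, it suffices by theorem~\ref{thm:atoms} to show that any set $Y$ which is Russell-free in $\mathcal N$ is well-orderable there. Let $Y$ be fixed by $H_d$ and $\Gamma_m$. For $c\ge d$, let $Y_c$ be the set of members of $Y$ that are fixed by $H_c$, so that $Y=\bigcup_cY_c$. The group $\Gamma_m$ acts on $Y_c$, and its orbits are finite, because each element is fixed by some $\Gamma_n$.

We claim first that each $Y_c$ is fixed pointwise by some $\Gamma_n$. If not, choose for every $n\ge m$ a $\Gamma_m$-orbit $O_n\subseteq Y_c$ containing an element moved by $\Gamma_n$. The sequence of these finite sets is fixed by $H_c$ and $\Gamma_m$, and so it belongs to $\mathcal N$. Its union is not fixed pointwise by any $\Gamma_n$, and so it is not countable in $\mathcal N$. This contradicts the assumption that $Y$ is Russell-free.

We claim next that $Y=Y_d$. Let $y\in Y_{d+r}$, where $r\geq1$, and take $n$ such that $\Gamma_n$ fixes $Y_{d+2r}$ pointwise. Choose $b\in k$ and $\sigma\in\Gamma_n$ with $\sigma b\neq b$, and let $V$ be the span of the vectors
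\[ v_i=e_{d+i}+b\,e_{d+r+i}\qquad(i<r). \]
The sum $L_d\oplus V\oplus\sigma V$ is direct. Take $g\in H_d$ with $ge_{d+i}=v_i$ for all $i<r$, and put $y'=gy\in Y$ and $L=L_d\oplus V$. Then $y'$ is fixed by $\Fix(L)$. Since $L\subseteq L_{d+2r}$, we have $y'\in Y_{d+2r}$, and hence $\sigma y'=y'$. So $y'$ is fixed by $\Fix(\sigma L)=\Fix(L_d\oplus\sigma V)$ as well.

Now let $\tau\in H_d$ be arbitrary, and choose an $r$-dimensional subspace $W$ meeting $L+\tau L$ only in $0$. Some member of $\Fix(L)$ carries $\sigma V$ onto $W$. As it fixes $y'$, it follows that $y'$ is fixed by $\Fix(L_d\oplus W)$. By the choice of $W$, some $\rho\in\Fix(L_d\oplus W)$ agrees with $\tau$ on $L$, and therefore $\tau y'=\rho y'=y'$. Thus $H_d$ fixes $y'$, and so $y=g^{-1}y'=y'$ belongs to $Y_d$.

By the two claims, $Y$ is fixed pointwise by $H_d$ and by some $\Gamma_n$. So it is well-orderable in $\mathcal N$, as required.
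\end{proof}

Another classical principle lying strictly between \MC\ and \LW\ in \ZFA\ is the antichain principle, which says that every partial order has a maximal set of pairwise incomparable elements. It holds in the basic Fraenkel model~\cite[chapter~9]{Jech}, and so by the proof above it does not imply \KM.

\begin{question}
Over \ZFA, does the Krein--Milman theorem imply the antichain principle? Does it imply the Hahn--Banach theorem?
\end{question}

\end{document}
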